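\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\numberwithin{equation}{section}

\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Xbar}{\overline{X}}
\newcommand{\ghat}{\widehat{g}}
\newcommand{\gtil}{\widetilde{\gamma}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\defname}[1]{{\bfseries\itshape #1}}

\begin{document}

\title{Poincar\'e--Einstein metrics with positive conformal infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which simply connected closed manifolds of dimension $n\ge5$ bound a Poincar\'e--Einstein manifold whose conformal infinity has positive Yamabe constant. They are exactly the oriented boundaries that admit positive scalar curvature, and the Yamabe constant can be kept above a positive number depending only on $n$. We also prove a converse, up to concordance, to the obstruction of Gursky, Han, and Stolz, for fillings that are $2$-connected relative to the boundary.
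\end{abstract}

\maketitle

\section{Introduction}

Let $\Xbar$ be a compact $(n+1)$-manifold with interior $X$ and boundary $M$, having no closed components, and let $\xi$ be a defining function for $M$. A metric $g$ on $X$ is \defname{conformally compact} if $\xi^2g$ extends to a metric on $\Xbar$. The conformal class $[\gamma]$ induced on $M$ is its \defname{conformal infinity}. We call $g$ a \defname{Poincar\'e--Einstein metric} if $\Rc(g)=-ng$, the extension is of class $C^2$, and $[\gamma]$ is smooth. The conformal infinity is \defname{positive} if it contains a metric of positive scalar curvature, or equivalently if its Yamabe constant $Y(\gamma)$ is positive.

Since the work of Graham and Lee \cite{GL}, a central problem has been to decide what can occur as a conformal infinity. Bahuaud and Lee \cite{BL} studied the local side of this problem, and showed that the conformal infinity can be rougher than the curvature decay of $g$ suggests. Our subject is the global side, in the positive case. This is the case singled out by the AdS/CFT correspondence \cite{WY}, and the one in which the sharpest structure theorems are available \cite{Lee95,LQS,Qing}. Which closed manifolds carry a positive conformal infinity, and how complicated can their fillings be?

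Several restrictions are known. Witten and Yau \cite{WY} proved that a connected filling with positive conformal infinity has connected boundary; see also \cite{CG}. By work of Lee and Qing \cite{Lee95,Qing}, such a filling has a compactification with positive scalar curvature and totally geodesic boundary. Gursky and Han \cite{GH} and Gursky, Han, and Stolz \cite{GHS} turned this into an obstruction. If $\Xbar$ is spin of dimension $4j\ge8$ and $M$ admits positive scalar curvature, then infinitely many components of the space of positive conformal classes contain no conformal infinity of an Einstein metric on $X$.

Much less is known about existence. In dimension four there is Anderson's degree theory \cite{And08}, and there are recent compactness and existence theorems for the $4$-ball \cite{ChG,Lor,MWYZ}. In higher dimensions the examples we know of come from hyperbolic quotients, symmetric ans\"atze, and their perturbations \cite{Biq,Lee06}. The closest earlier work is that of Mazzeo and Pacard \cite{MP}, who proved that boundary connected sums preserve both the Einstein condition and positivity. They used this to study which $3$-manifolds of positive scalar curvature occur at infinity, and they observed that their construction has no direct extension to surgery along submanifolds of positive dimension.

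Our main result answers the first question above for simply connected manifolds of dimension at least five. For a closed spin $n$-manifold $M$, let $\alpha(M)\in KO_n$ be the index of the Dirac operator \cite{Hit}.

\begin{maintheorem}\label{thm:main}
For each $n\ge5$ there is a constant $Y_n>0$ such that the following are equivalent for every closed simply connected $n$-manifold $M$.
\begin{enumerate}
\item[(a)] $M$ bounds a Poincar\'e--Einstein manifold with positive conformal infinity.
\item[(b)] $M$ bounds a compact oriented manifold, and either $M$ is not spin or $\alpha(M)=0$.
\item[(c)] $M$ bounds a Poincar\'e--Einstein manifold whose conformal infinity has Yamabe constant at least $Y_n$.
\end{enumerate}
\end{maintheorem}

By the theorems of Gromov--Lawson \cite{GrL} and Stolz \cite{Sto}, condition (b) says that $M$ is an oriented boundary and admits positive scalar curvature. It holds for every simply connected closed manifold of dimension $6$ or $7$, and in particular for all the exotic $7$-spheres.

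The next theorem shows that a fixed lower bound on the Yamabe constant leaves the topology of the filling largely free. An Einstein metric is \defname{nondegenerate} if $\Delta_L+2n$ has no $L^2$ kernel, where $\Delta_L$ is the Lichnerowicz Laplacian. All nearby conformal infinities are then fillable as well \cite[Theorem A]{Lee06}.

\begin{maintheorem}\label{thm:uniform}
For each $n\ge4$ there are constants $Y_n,C_n>0$ such that every compact $(n+1)$-manifold built from handles of index at most $n-2$ carries a nondegenerate Poincar\'e--Einstein metric with $|\Rm|\le C_n$ and $Y(\gamma)\ge Y_n$.
\end{maintheorem}

Thus every finitely presented group is the fundamental group of such an Einstein manifold in each dimension $n+1\ge5$. By the volume comparison of Li, Qing, and Shi \cite{LQS}, all these metrics are uniformly noncollapsed at every point and scale. Their pinching theorem shows that $Y_n$ cannot be close to $Y(\bS^n)$, for then the curvature would be negative. The bound $n-2$ on the index is sharp, as $T^{n-1}\times D^2$ shows.

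Two metrics of positive scalar curvature on $M$ are \defname{concordant} if they are the ends of a metric of positive scalar curvature on $M\times[0,1]$ that is a product near the boundary.

\begin{maintheorem}\label{thm:concordance}
Let $n\ge5$, suppose $(\Xbar,M)$ is $2$-connected, and let $\gamma$ be a metric of positive scalar curvature on $M$. Then $\gamma$ is concordant to a representative of the conformal infinity of a Poincar\'e--Einstein metric on $X$ if and only if $\gamma$ extends to a metric of positive scalar curvature on $\Xbar$ that is a product near $M$. Exactly one concordance class has this property.
\end{maintheorem}

These theorems do not prescribe the conformal class itself, and they do not cover $n=3$.

As in \cite{GL,BL}, we construct an approximate solution and correct it in intrinsic H\"older spaces. The building blocks are the topological black holes \cite{Bir}, a family of Einstein metrics that joins hyperbolic space to the AdS soliton. They were used for gluing on closed manifolds by Anderson \cite{And06} and by Fine and Premoselli \cite{FP}. We let their parameter vary slowly, an idea that appears in formal expansions in the physics literature \cite{MW}.

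Two observations drive the proof. First, the linearized equation has a scalar supersolution that works for the whole family. This gives estimates that do not deteriorate as handles are added. Second, at infinity the change of parameter is a change of cone angle along a submanifold of codimension two. If the logarithm of the parameter is concave in a suitable variable, the unbounded term that this adds to the scalar curvature has the right sign. What remains is a surgery estimate of the kind proved by Ammann, Dahl, and Humbert \cite{ADH}.

Section \ref{sec:prelim} contains the linear theory and Section \ref{sec:model} the model metrics. Section \ref{sec:extend} extends an approximate solution over a handle, and Section \ref{sec:yamabe} estimates the resulting Yamabe constant. We solve the Einstein equation in Section \ref{sec:einstein} and deduce the three theorems in Section \ref{sec:proof}.

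\section{Analytic preliminaries}\label{sec:prelim}

\subsection{Function spaces}
Throughout, $n\ge4$ and $\Delta=\tr\nabla^2$. For a tensor $u$ we write $|u|_j=\sum_{i\le j}|\nabla^iu|$. We let $I_g$ denote the curvature tensor of constant curvature $1$ built from $g$, and put $E=E(g)=\Rc(g)+ng$. On symmetric $2$-tensors, let
\[
P=\Delta_L+2n=\nabla^*\nabla-\mathcal R,\qquad
\mathcal Rh=2\mathring Rh-E\circ h-h\circ E,
\]
where $(\mathring Rh)_{ij}=R_{ikjl}h^{kl}$ is normalized by $\mathring Rg=\Rc$. The function $\Lambda$ is the largest eigenvalue of $\mathcal R$. It depends in a Lipschitz manner on the curvature.

Suppose $g$ is complete and $|\Rm|_1\le A$. After pulling back by the exponential map at a point $x$, there is a harmonic chart in which the metric is controlled in $C^{2,1/2}$. The radius of the chart and the bounds depend only on $n$ and $A$. For $j\le2$ and a positive function $w$ with $|d\log w|$ bounded, define
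\[
\|h\|_{j;w}=\sup_x\,w(x)^{-1}\|h\|_{C^{j,1/2}(\text{chart at }x)}.
\]
Omitting $w$ means $w=1$. When $g$ is conformally compact and $w$ is comparable to $\xi^\mu$, this norm defines the space $C^{j,1/2}_\mu$ of \cite{Lee06}.

A conformally compact metric is \defname{asymptotically hyperbolic} if $|d\xi|_{\xi^2g}=1$ on $M$. We use the following case of \cite[Theorem C and Proposition D]{Lee06}.

\begin{prop}\label{prop:lee}
Let $g$ be asymptotically hyperbolic with a $C^{2,1/2}$ compactification, and let $0<\mu<n$. Then the indicial operator of $P$ at the weight $\mu$ is invertible, and $P\colon C^{2,1/2}_\mu\to C^{0,1/2}_\mu$ is Fredholm of index zero, with kernel equal to the $L^2$ kernel of $P$.
\end{prop}

\subsection{Admissible pairs}
Let $A=A(n)$ be a constant, to be fixed in Section \ref{sec:model}. Let $g$ be an asymptotically hyperbolic metric with a smooth compactification, and let $w$ be a smooth positive function on $X$. We call $(g,w)$ an \defname{$\varepsilon$-admissible pair} if
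\begin{enumerate}
\item[(A1)] $\sup|\Rm|_1$, $\sup w$, and $\sup|d\log w|$ are less than $A$;
\item[(A2)] $\inf w^{-1}(-\Delta-\Lambda)w>1/10$;
\item[(A3)] $\sup w^{-1}|E|_1<\varepsilon$;
\item[(A4)] $w/\xi$, $\xi/w$, and $|\nabla^2w|/w$ are bounded.
\end{enumerate}
The bounds in (A4) may depend on the pair. The next estimate does not. It is the maximum principle method of \cite{GL}.

\begin{lemma}\label{lem:linear}
For an admissible pair, $P\colon C^{2,1/2}_\mu\to C^{0,1/2}_\mu$ is an isomorphism for $0<\mu<n$. Moreover, $\|h\|_{2;w}\le C\|Ph\|_{0;w}$ for $h\in C^{2,1/2}_1$, with $C$ depending only on $n$.
\end{lemma}

\begin{proof}
Kato's inequality gives $\Delta|h|\ge-\Lambda|h|-|Ph|$ where $h\ne0$. By (A2), the bounded function $\phi=|h|/w$ satisfies
\[
\Delta\phi+2\langle d\log w,d\phi\rangle\ge\tfrac1{10}\phi-|Ph|/w
\]
there. If $h\not\equiv0$, the Omori--Yau principle applied to $\phi^2$ gives a sequence of points along which $\phi\to\sup\phi$, $|d\phi|\to0$, and $\limsup\Delta\phi\le0$. Hence $\sup\phi\le10\sup|Ph|/w$. Interior Schauder estimates and (A1) now give the stated inequality. In particular $P$ is injective for $\mu=1$, and Proposition \ref{prop:lee} gives the first assertion.
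\end{proof}

\section{A family of model metrics}\label{sec:model}

Let $\bD$ be a closed hemisphere of the unit $2$-sphere, with height function $\rho\in[0,1]$ and angular coordinate $\theta$. For $\lambda\in[0,1]$, define
\[
u=1-\lambda\rho^2-(1-\lambda)\rho^n,\qquad
\ell=\frac{2}{n-(n-2)\lambda},\qquad
\sigma_\lambda=\frac{d\rho^2}{u}+\ell^2u\,d\theta^2.
\]
Write $\rho=\cos\varphi$ and $u=\Pi\sin^2\varphi$. Then $\Pi$ is a smooth positive function of $(\rho,\lambda)$, equal to $1/\ell$ at $\rho=1$, and
\[
\sigma_\lambda=\Pi^{-1}d\varphi^2+\ell^2\Pi\sin^2\varphi\,d\theta^2.
\]
So $\sigma_\lambda$ is a smooth metric on $\bD$, depending smoothly on $\lambda$. The metric $\sigma_1$ is round.

Given a Riemannian $(n-1)$-manifold $(F,\ghat)$ and a smooth function $\lambda\colon F\to[0,1]$, put
\begin{equation}\label{eq:G}
G=G(\ghat,\lambda)=\rho^{-2}(\ghat+\sigma_\lambda)
\end{equation}
on $F\times\operatorname{int}\bD$. We define the \defname{defect} of $(\ghat,\lambda)$ to be the function
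\[
\cD=|\Rm(\ghat)+\lambda I_{\ghat}|_1+|d\lambda|_2
\]
on $F$, with norms taken with respect to $\ghat$.

Suppose first that $\cD\equiv0$, so that $\lambda$ is constant and $\ghat$ has curvature $-\lambda$. With $R=1/\rho$ and $V=R^2-\lambda-(1-\lambda)R^{2-n}$, we have
\[
G=V^{-1}dR^2+\ell^2V\,d\theta^2+R^2\ghat.
\]
Choose an orthonormal frame with $e_1,e_2$ tangent to $\bD$ and the remaining $e_i$ tangent to $F$. The curvature operator is diagonal in this frame. With $m=(1-\lambda)\rho^n\in[0,1]$, the sectional curvatures are $-V''/2$, $-V'/2R$, and $-(\lambda+V)/R^2$, that is,
\[
K_{12}=-1+\tfrac{(n-1)(n-2)}2m,\qquad
K_{1i}=K_{2i}=-1-\tfrac{n-2}2m,\qquad
K_{ij}=-1+m.
\]
It follows that $E(G)=0$. On the span of the metrics of the two factors, $\mathring R$ has trace $K_{12}+(n-2)K_{ij}$ and one eigenvalue $-n$. The other eigenvalue is therefore $1+\frac12(n-2)(n+1)m$. On the orthogonal complement its eigenvalues are $-K_{12}$, $-K_{1i}$, and $-K_{ij}$. Thus
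\[
\Lambda=2+(n-2)(n+1)m.
\]
Since $\Delta=R^{1-n}\partial_R(R^{n-1}V\partial_R)$ on functions of $R$, we obtain
\begin{equation}\label{eq:Ds}
\rho^{-s}(-\Delta-\Lambda)\rho^s
=s(n-s)-2+s(s+2-n)\lambda\rho^2+(s^2-n^2+n+2)m.
\end{equation}

Take $s=n-\frac34$. The term containing $\lambda\rho^2$ is nonnegative. The rest is affine in $m$, is at least $7/16$ at $m=0$, and equals $n/4$ at $m=1$. So \eqref{eq:Ds} is at least $7/16$. For $s=1$, it equals $n-3+O(\rho^2)$, uniformly in $\lambda$. Consequently, for a large constant $K_0=K_0(n)$, the function
\[
\psi=\rho+K_0\rho^{\,n-3/4}
\]
satisfies $(-\Delta-\Lambda)\psi\ge\frac14\psi$ for every $\lambda\in[0,1]$.

\begin{lemma}\label{lem:model}
There are constants $A_0\ge1$ and $\cD_0>0$, depending only on $n$, such that over each point of $F$ at which $\cD\le\cD_0$, the metric $G$ satisfies
\begin{gather*}
|\Rm|_1\le A_0,\qquad \psi\le A_0,\qquad |\psi|_2\le A_0\psi,\\
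(-\Delta-\Lambda)\psi\ge\tfrac15\psi,\qquad |E|_1\le A_0\cD\rho.
\end{gather*}
\end{lemma}

\begin{proof}
Use normal coordinates for $\ghat$ at $x\in F$. The $3$-jet of $(\ghat,\lambda)$ at $x$ is within $C\cD(x)$ of the jet of a space form of curvature $-\lambda(x)$ paired with the constant $\lambda(x)$. These model jets form a compact set.

Let $\partial_i$ be coordinate fields on $F\times\bD$. In the frame $\rho\partial_i$, the connection coefficients of $G$ and the components of $\Rm$, $\nabla\Rm$, $d\log\rho$, and $\nabla^2\log\rho$ are smooth functions of this $3$-jet and of the point of $\bD$, up to and including $\rho=0$. Since $u=1$ at $\rho=0$, the components of $E$ are divisible by $\rho$. The components of $\rho^{-1}E$ and $\rho^{-1}\nabla E$ are therefore also smooth functions of the same data, and they vanish at the model jets. All the claims follow from the case $\cD\equiv0$ by compactness and the mean value theorem.
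\end{proof}

From now on, $A=A_0+3$.

\begin{lemma}\label{lem:seeds}
For every $\varepsilon>0$, the ball carries an $\varepsilon$-admissible pair with positive conformal infinity. So does $F\times D^2$, whenever $F$ is a closed $(n-1)$-manifold admitting positive scalar curvature.
\end{lemma}

\begin{proof}
On hyperbolic space take $w=1/\cosh d$, where $d$ is the distance from a point. Then $(-\Delta-\Lambda)w=(n-3+2w^2)w$.

On $F\times\bD$ take $\lambda=0$ and $w=\psi$, and let $\ghat$ be a large constant multiple of a metric of positive scalar curvature. The defect is as small as we wish, so Lemma \ref{lem:model} applies. The conformal infinity is the class of the product metric $\ghat+\ell^2d\theta^2$.
\end{proof}

\section{Extension over a handle}\label{sec:extend}

\begin{prop}\label{prop:handle}
For each $\varepsilon>0$ there is a constant $Y_*=Y_*(n,\varepsilon)>0$ with the following property. Suppose $\Xbar$ carries an $\varepsilon$-admissible pair $(g,w)$ with positive conformal infinity $[\gamma]$. Let $\Xbar'$ be obtained by attaching a handle of index $k$, where $1\le k\le n-2$. Then for every $Y'<\min(Y(\gamma),Y_*)$, the manifold $\Xbar'$ carries an $\varepsilon$-admissible pair whose conformal infinity has Yamabe constant greater than $Y'$.
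\end{prop}

We will construct pairs $(g_T,w_T)$ and let $T\to\infty$. Admissibility is proved in this section and the Yamabe estimate in the next. Constants $C$ and terms $O(\cdot)$ and $o(1)$ may depend on $g$, $w$, $\varepsilon$, and the attaching map, but not on $T$. Constants $C_n$ depend only on $n$. Fix a smooth nondecreasing function $\chi$ that is $0$ on $(-\infty,\frac14]$ and $1$ on $[\frac34,\infty)$.

\subsection{Coordinates}
Choose the representative $\gamma$ to have positive scalar curvature. By \cite[Lemma 5.2]{GL}, there is a collar on which $g=t^{-2}(dt^2+\gamma_t)$, with $\gamma_t$ smooth and $\gamma_0=\gamma$.

Put $q=n-k\ge2$, and let $\Sigma\cong\bS^{k-1}$ be the attaching sphere, with induced metric $g_\Sigma$. After an isotopy, the attaching map is the normal exponential map of an orthonormal framing. It gives normal coordinates $z=(x,y)\in\bR^{q-1}\times\bR^2$ in which $\gamma$ agrees along $\Sigma$ with $\gamma_*=g_\Sigma+|dz|^2$. Define
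\begin{gather*}
r=|(z,t)|,\qquad v=|(y,t)|,\qquad \rho=t/v,\qquad \eta=v/r,\\
\tau=-\log r,\qquad p=-\log\eta.
\end{gather*}
Thus $t=r\rho\eta$. The point $(z,t)/r$ lies in the hemisphere $\bS^{q+1}_+$. The interior of this hemisphere is identified with $\bS^{q-1}_+\times\operatorname{int}\bD$ by means of $(x,v)/r$ and $(y,t)/v$. Here $\bS^{q-1}_+$ is the open hemisphere, with height function $\eta$. The round metric of $\bS^{q+1}_+$ becomes $g_{\bS^{q-1}}+\eta^2\sigma_1$.

For a Riemannian $k$-manifold $(B,b)$, put
\[
F=B\times\bS^{q-1}_+,\qquad g_F=\eta^{-2}(b+g_{\bS^{q-1}}).
\]
Then
\begin{equation}\label{eq:lambda1}
G(g_F,1)=(\rho\eta)^{-2}(b+g_{\bS^{q+1}}).
\end{equation}
When $b=d\tau^2+e^{2\tau}g_\Sigma$, this is the metric $H=t^{-2}(dt^2+\gamma_*)$.

\subsection{The metric}
Let $\chi_T=1-\chi(\tau-T)$ near $\Sigma$, extended by $1$ away from $\Sigma$. On the \defname{outer region} $\Xbar\smallsetminus\{r<e^{-T-1}\}$, set $g_T=g$ away from $\Sigma$ and
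\[
g_T=t^{-2}\big(dt^2+\gamma_*+\chi_T(\gamma_t-\gamma_*)\big)
\]
near $\Sigma$. The $j$th coordinate derivatives of $\chi_T(\gamma_t-\gamma_*)$ are $O(r^{1-j})$. Rescaling coordinates by the height $t\le r$ of a given point, we find that near $\Sigma$
\begin{equation}\label{eq:outer}
|g_T-H|_3\le Cr,\qquad |\Rm(g_T)+I_{g_T}|_1\le Ct.
\end{equation}

Next we close up the base $B$. For $\tau\le4T$, let
\[
b=d\tau^2+f^2g_\Sigma,\qquad f'/f=\kappa:=1-\chi(\tau/T-3),
\]
with $f=e^\tau$ for $\tau\le3T$. Choose once and for all a metric $b_0$ on $D^k$ that is a product with $g_\Sigma$ near the boundary. Attach $(D^k,f(4T)^2b_0)$ at $\tau=4T$. All functions of $\tau$ below are constant near $4T$, and we extend them as constants over this cap. The part of $B$ with $\tau\ge T$, including the cap, is a $k$-disk. On it $f\ge e^T$, so
\begin{equation}\label{eq:Rmb}
|\Rm(b)+\kappa^2I_b|_1=o(1).
\end{equation}

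Fix a smooth, convex, nonincreasing function $\Theta$ on $[0,\infty)$ that vanishes on $[1,\infty)$ and has $\Theta(\frac12)=1$. For a constant $a>0$ to be chosen below, define $\lambda=e^l$ on $F$ by
\begin{equation}\label{eq:l}
l=-a\,\chi(\tau/T-2)\,\Theta(p/T).
\end{equation}
On the \defname{inner region}, where $\tau\ge T+1$, set
\[
g_T=G(\lambda^{-1}g_F,\lambda).
\]
For $T+1\le\tau\le2T$ this equals $H$, so the two definitions fit together.

Topologically, we have removed a half-tube around $\Sigma$ and glued in $D^k\times\bS^{q+1}_+$ along $\Sigma\times\bS^{q+1}_+$. The result is $\Xbar'$. Where $\eta>0$, the metric $g_T$ is smoothly conformally compact by \eqref{eq:G}. Where $p\ge T$ we have $\lambda=1$, and it is smoothly conformally compact by \eqref{eq:lambda1}. It is asymptotically hyperbolic, and $\rho\eta$ is a defining function on the inner region.

\begin{lemma}\label{lem:defect}
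On the inner region, the defect of $(\lambda^{-1}g_F,\lambda)$ is at most $C_ne^{-a}+o(1)$. Where $p\ge T$, it is at most $C\eta^2$.
\end{lemma}

\begin{proof}
The metric $\eta^{-2}g_{\bS^{q-1}}$ is hyperbolic, and $\eta^{-1}=e^p$ is the hyperbolic cosine of the distance from the pole. Thus $g_F$ is a warped product over hyperbolic space with fiber $B$. The curvature formulas for a warped product give
\[
\Rm(g_F)+I_{g_F}=\eta^{-2}(\Rm(b)+I_b)
\]
as covariant tensors, and hence
\begin{equation}\label{eq:RmF}
|\Rm(g_F)+I_{g_F}|_1\le C_n\eta^2|\Rm(b)+I_b|_1.
\end{equation}
This proves the second assertion, since $\lambda=1$ for $p\ge T$.

The forms $dp$ and $d\tau$ and their first two covariant derivatives are bounded with respect to $g_F$. Hence $|dl|_2=O(1/T)$. Since $\lambda\le1$, the formula for a conformal change of metric gives
\[
\cD\le C_n\lambda\eta^2|\Rm(b)+I_b|_1+o(1).
\]
By \eqref{eq:Rmb}, the factor $|\Rm(b)+I_b|_1$ is $o(1)$ for $\tau\le3T$ and at most $C_n$ elsewhere. For $\tau\ge3T$, either $p\le T/2$ and $\lambda\le e^{-a}$, or else $\eta^2\le e^{-T}$.
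\end{proof}

We now fix $a=a(n,\varepsilon)$ so large that, for large $T$, the defect is less than $\min(\cD_0,\varepsilon/(2A_0))$. It is important that $a$ does not depend on $(g,w)$ or on $T$.

\subsection{The weight}
Fix a smooth convex function $\Psi$ that vanishes on $(-\infty,0]$ and has $\Psi'=1$ on $[1,\infty)$. Define
\[
\Omega=e^{-\Psi(p-T)},\qquad
\varpi=\exp\big(-\sqrt T\,(1-\chi(\tau/T))\big),\qquad
w_1=\psi\,\Omega\,\varpi.
\]
We have $\eta\le\Omega\le1$, and $\Omega/\eta$ is bounded for each $T$. With respect to $g_F$,
\[
|dp|^2=1-\eta^2\le1,\qquad \Delta p=(q-1)+(k-1)|dp|^2\ge1.
\]
Since $0\le\Psi'\le1$ and $\Psi''\ge0$, it follows that
\[
\Delta\Omega/\Omega=(\Psi'^2-\Psi'')|dp|^2-\Psi'\Delta p\le0.
\]
Where $\Omega$ is not constant we have $\lambda=1$, so $\Delta_G\Omega=\rho^2\Delta_{g_F}\Omega\le0$. Also $d\psi$ is orthogonal to $d\Omega$. Therefore $\psi\Omega$ satisfies the inequality $(-\Delta-\Lambda)(\psi\Omega)\ge\frac15\psi\Omega$ on the inner region, by Lemma \ref{lem:model}.

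The same argument applies to $H$ for small $r$, because its defect is $O(r^2)$ by \eqref{eq:RmF}. In addition $|\psi\Omega|_2\le C\psi\Omega$ and $|d\log\varpi|_1=o(1)$. Using \eqref{eq:outer} to pass from $H$ to $g_T$, we obtain $r_0>0$, independent of $T$, such that for large $T$
\begin{equation}\label{eq:w1}
(-\Delta-\Lambda)w_1\ge\tfrac16w_1,\qquad
|d\log w_1|\le A_0+2,\qquad |w_1|_2\le Cw_1
\end{equation}
with respect to $g_T$, on the inner region and wherever $r\le r_0$. Decrease $r_0$ so that $w\le1$ for $r\le r_0$.

Let $\chi_0$ be a smooth cutoff function on $\Xbar$, supported in $\{r<r_0\}$ and equal to $1$ near $\Sigma$. Define
\[
w_T=\chi_Tw+\chi_0w_1
\]
on the outer region, and $w_T=w_1$ on the inner region.

\begin{lemma}\label{lem:admissible}
For large $T$, the pair $(g_T,w_T)$ is $\varepsilon$-admissible.
\end{lemma}

\begin{proof}
Condition (A4) holds because $\psi\Omega$ is comparable to $\rho\eta$ for each $T$. Also $\sup w_T\le\max(\sup w,A_0+1)<A$. We check the remaining conditions on three sets.

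Away from $\{\tau\ge T\}$, we have $g_T=g$ and $w_T=w+\chi_0w_1\ge w$, so the bounds on $\Rm$ and $E$ persist. Since $\chi_0$ is smooth on $\Xbar$, we have $|d\chi_0|_1\le Ct\le Cw$. On the support of $d\chi_0$, we have $w_1\le A_0e^{-\sqrt T}$. Thus the terms in which $\chi_0$ is differentiated are $o(1)w$. The required bounds on $(-\Delta-\Lambda)w_T$ and $dw_T$ follow from \eqref{eq:w1} and the strict inequalities for $w$.

For $T\le\tau\le T+1$, we have $\varpi=1$, so $w_1\ge\rho\eta=t/r$. By (A4) and \eqref{eq:outer},
\[
|\chi_Tw|_2+|E|_1\le Ct\le Ce^{-T}w_1.
\]
The conditions follow from \eqref{eq:outer} and \eqref{eq:w1}.

On the inner region, (A1) and (A2) follow from Lemma \ref{lem:model} and \eqref{eq:w1}. Moreover $|E|_1/w_T\le A_0\cD/\Omega$. This is less than $\varepsilon/2$ where $p\le T$, by the choice of $a$. Where $p\ge T$, it is at most $C\eta\le Ce^{-T}$ by Lemma \ref{lem:defect}.
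\end{proof}

\section{The Yamabe constant}\label{sec:yamabe}

We complete the proof of Proposition \ref{prop:handle}. Write $S$ for scalar curvature, and put
\[
c_n=\tfrac{4(n-1)}{n-2},\qquad L=-c_n\Delta+S,\qquad
\cE(\phi)=\int\phi L\phi,\qquad 2^*=\tfrac{2n}{n-2}.
\]
The Yamabe constant is the infimum of $\cE(\phi)/\|\phi\|_{2^*}^2$. We regard test functions as conformal densities, so that these quantities may be computed in any local representative.

On the boundary of the outer region, the conformal infinity of $g_T$ is represented by $\gamma_T=\gamma_*+\chi_T(\gamma-\gamma_*)$. On the boundary $B\times\bS^q$ of the inner region it is represented by $\lambda^{-1}g_F+\ell^2d\theta^2$ where $\eta>0$. Multiplying by $\lambda\eta^2$ gives the smooth representative
\[
\gtil=b+g_{\bS^{q-1}}+\beta^2\eta^2d\theta^2,\qquad
\beta=\frac{2\sqrt\lambda}{n-(n-2)\lambda}.
\]
It equals $b+g_{\bS^q}$ where $\lambda=1$, and so equals $r^{-2}\gamma_*$ for $T+1\le\tau\le2T$. Note that
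\begin{equation}\label{eq:beta}
\tfrac2n\,e^{-a\Theta(0)/2}\le\beta\le1.
\end{equation}

\begin{lemma}\label{lem:scalar}
$S_{\gtil}\ge q(q-1)-k(k-1)\kappa^2-o(1)$.
\end{lemma}

\begin{proof}
Put $\zeta=\log\beta$. The metric $\gtil$ is a warped product over $b+g_{\bS^{q-1}}$ with circle fiber and warping function $e^{\zeta-p}$. In this proof $|dp|$ is measured in the round metric of $\bS^{q-1}_+$, for which $\Delta p=q-1+|dp|^2$. Hence
\begin{align*}
S_{\gtil}
&=S_b+(q-1)(q-2)-2e^{p-\zeta}(\Delta_b+\Delta_{\bS^{q-1}})e^{\zeta-p}\\
&=S_b+q(q-1)+2|dp|^2(\zeta_p-\zeta_p^2-\zeta_{pp})-2(q-1)\zeta_p-2\Delta_b\beta/\beta.
\end{align*}
The last two terms are $O(1/T)$, and $S_b=-k(k-1)\kappa^2+o(1)$ by \eqref{eq:Rmb}.

The factor $|dp|^2=e^{2p}-1$ is unbounded, so we need the sign of the term containing it. As a function of $l\le0$, $\zeta$ has first derivative in $[\frac12,\frac{n-1}2]$ and second derivative bounded by $C_n$. Since $\Theta$ is nonincreasing and convex, \eqref{eq:l} gives $0\le l_p\le C/T$ and $l_{pp}\le0$. Therefore
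\[
\zeta_p-\zeta_p^2-\zeta_{pp}\ge\tfrac12l_p-C_nl_p^2\ge0
\]
for large $T$.
\end{proof}

\begin{lemma}\label{lem:gap}
For large $T$ and every test function $\phi$ on $\partial\Xbar'$,
\[
\cE(\phi)\ge\tfrac12\int_{\{\tau\ge T+1\}}\phi^2\,dV_{\gtil}.
\]
\end{lemma}

\begin{proof}
For any smooth positive $U$, integration by parts gives $\cE(\phi)\ge\int(LU/U)\phi^2$, and the right side is conformally invariant. It suffices to find $U$ with $LU>0$ on the outer region and $L_{\gtil}U\ge\frac12U$ on the inner region.

Let $\nu=(q-1)/2>0$. Near $\Sigma$, the $j$th derivatives of $\gamma_T-\gamma_*$ are $O(r^{1-j})$, so
\[
L_{\gamma_T}r^{-\nu}=(c_n\nu^2+O(r))\,r^{-\nu-2}.
\]
Choose a cutoff function $\chi_1$, independent of $T$ and equal to $1$ near $\Sigma$, on whose support the coefficient is at least $c_n\nu^2/2$. On the outer region take
\[
U=K\chi_T+\chi_1r^{-\nu}
\]
in the representative $\gamma_T$. Since $S_\gamma>0$, we can fix $K$ so large that $KS_\gamma$ dominates the terms in which $\chi_1$ is differentiated. For $T\le\tau\le T+1$, the term $L(K\chi_T)=O(r^{-2})$ is negligible compared with $r^{-\nu-2}$. Thus $LU>0$ for large $T$.

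In the representative $\gtil=r^{-2}\gamma_*$, the density $r^{-\nu}$ becomes $r^{(n-2)/2-\nu}=e^{-(k-1)\tau/2}$. So we may continue $U$ over the inner region as $f^{-(k-1)/2}$. Then
\[
\Delta_{\gtil}U=\Delta_bU+\langle d\zeta,dU\rangle
=\big(-\tfrac14(k-1)^2\kappa^2+o(1)\big)U.
\]
Since $k+q=n$, we have
\[
\tfrac14c_n(k-1)^2-k(k-1)=\tfrac14c_n(q-1)^2-q(q-1).
\]
Lemma \ref{lem:scalar} now gives
\[
L_{\gtil}U/U\ge(1-\kappa^2)\,q(q-1)+\kappa^2\,\tfrac{n-1}{n-2}(q-1)^2-o(1)\ge1-o(1),
\]
because $q\ge2$.
\end{proof}

We next prove a Sobolev inequality on each of two overlapping pieces.

Suppose $\phi$ is supported in the inner region. Lemma \ref{lem:gap} and the bound $S_{\gtil}\ge-n^2$ give
\[
\int(|d\phi|^2+\phi^2)\,dV_{\gtil}\le C_n\cE(\phi).
\]
For large $T$, the metric $b+g_{\bS^q}$ has curvature and injectivity radius bounds on this region that depend only on $n$, since $f\ge e^T$ and $0\le\kappa\le1$. By \eqref{eq:beta}, $\gtil$ is bi-Lipschitz to it with a constant depending only on $n$ and $a$. The Sobolev inequality therefore gives
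\begin{equation}\label{eq:inner}
\cE(\phi)\ge Y_*\|\phi\|_{2^*}^2,\qquad Y_*=Y_*(n,\varepsilon)>0.
\end{equation}

Suppose instead that $\phi$ is supported outside $\{\tau\ge2T\}$. Then $\phi$ is also a test function on $M\smallsetminus\Sigma$, and we may use the representative $\gamma_T$, extended as $\gamma_*$ for $\tau\ge T+1$. It differs from $\gamma$ only for $\tau\ge T$, where
\[
|\gamma_T-\gamma|\le Ce^{-T},\qquad |S_{\gamma_T}-S_\gamma|\le Ce^{-T}r^{-2}.
\]
Because $\Sigma$ has codimension $q+1\ge3$, Hardy's inequality bounds the integral of $r^{-2}\phi^2$ near $\Sigma$ by $C\|\phi\|_{H^1(\gamma)}^2$. This is at most $C\cE_\gamma(\phi)$, since $S_\gamma>0$. Thus
\begin{equation}\label{eq:outerY}
\cE(\phi)\ge(1-o(1))\,\cE_\gamma(\phi)\ge(Y(\gamma)-o(1))\|\phi\|_{2^*}^2.
\end{equation}

Finally, choose functions $\vartheta_1,\vartheta_2$ with $\vartheta_1^2+\vartheta_2^2=1$, supported in these two pieces respectively, that vary only for $T+1<\tau<2T$ and satisfy $|d\vartheta_i|_{\gtil}\le C/T$. For any $\phi$, Lemma \ref{lem:gap} gives
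\[
\cE(\vartheta_1\phi)+\cE(\vartheta_2\phi)
=\cE(\phi)+c_n\int(|d\vartheta_1|^2+|d\vartheta_2|^2)\phi^2
\le(1+CT^{-2})\,\cE(\phi).
\]
The triangle inequality in $L^{2^*/2}$ gives $\|\phi\|_{2^*}^2\le\|\vartheta_1\phi\|_{2^*}^2+\|\vartheta_2\phi\|_{2^*}^2$. Combining these with \eqref{eq:inner} and \eqref{eq:outerY}, we see that the new Yamabe constant is at least $\min(Y(\gamma),Y_*)-o(1)$. Together with Lemma \ref{lem:admissible}, this proves Proposition \ref{prop:handle}. \qed

\section{Einstein metrics}\label{sec:einstein}

We use the Bianchi gauge \cite{Biq}. Let $\mathcal B_g=\delta_g+\frac12d\tr_g$, and for a fixed background metric $g$ define
\[
Q(g')=\Rc(g')+ng'+\delta_{g'}^*\mathcal B_gg'.
\]
The linearization of $2Q$ at $g$ is $P$, so
\[
2Q(g+h)=2E+Ph+N(h),\qquad N(0)=0.
\]
If $|\Rm|_1\le A$ and $h,h'$ are small in $C^{2,1/2}$, then in each of the charts of Section \ref{sec:prelim},
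\begin{equation}\label{eq:N}
\|N(h)-N(h')\|_{C^{0,1/2}}\le C_n\big(\|h\|_{C^{2,1/2}}+\|h'\|_{C^{2,1/2}}\big)\|h-h'\|_{C^{2,1/2}}.
\end{equation}

\begin{prop}\label{prop:einstein}
There is $\varepsilon=\varepsilon(n)>0$ such that if $(g,w)$ is an $\varepsilon$-admissible pair on $\Xbar$, then $X$ carries a nondegenerate Poincar\'e--Einstein metric $g'$ with $|\Rm(g')|\le2A$ and the same conformal infinity as $g$.
\end{prop}

\begin{proof}
By (A1) and (A3), $\|E\|_{0;w}\le C_n\varepsilon$ and $\|h\|_2\le A\|h\|_{2;w}$. By Lemma \ref{lem:linear} and \eqref{eq:N}, for small $\varepsilon$ the map $h\mapsto-P^{-1}(2E+N(h))$ is a contraction of a ball $\|h\|_{2;w}\le C_n\varepsilon$. Its fixed point gives a solution $g'=g+h$ of $Q(g')=0$, which is smooth in $X$ by elliptic regularity. Taking $\varepsilon$ smaller if necessary, we have $|\Rm(g')|\le2A$ and $\Rc(g')\le-g'$.

Let $\omega=\mathcal B_gg'$. Applying $\mathcal B_{g'}$ to the equation $Q(g')=0$ gives $\nabla^*\nabla\omega=\Rc(\omega)$ with respect to $g'$, so $\Delta|\omega|^2\ge2|\omega|^2$. Since $|\omega|=O(\xi)$, the maximum principle gives $\omega=0$. Hence $\Rc(g')=-ng'$.

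To obtain a $C^2$ compactification, we first find the leading terms of $h$, as in \cite{GL}. If $\xi^2\tilde g$ is a smooth metric on $\Xbar$, then $\xi^2Q(\tilde g)$ is smooth on $\Xbar$, and $|Q(g)|=O(\xi)$. The indicial operator of $P$ is invertible at the weights $1$ and $2$. We can therefore choose smooth tensors $k_1,k_2$ on $\Xbar$ in turn so that $h_0=\xi^{-2}(\xi k_1+\xi^2k_2)$ satisfies $Q(g+h_0)\in C^{0,1/2}_3$. Cutting $h_0$ off outside a thin collar makes $\|h_0\|_2$ small. Now
\[
P(h-h_0)=-2Q(g+h_0)-\big(N(h)-N(h_0)\big),
\]
and $h,h_0\in C^{2,1/2}_1$. By \eqref{eq:N}, if $h-h_0\in C^{2,1/2}_\mu$ with $\mu=1$ or $2$, the right side lies in $C^{0,1/2}_{\mu+1}$. Since $n>3$, two applications of Lemma \ref{lem:linear} give $h-h_0\in C^{2,1/2}_3$.

By \cite[Lemma 3.7]{Lee06}, a symmetric $2$-tensor in $C^{2,1/2}_5$ extends to a $C^{2,1/2}$ tensor on $\Xbar$ that vanishes on $M$. Thus $\xi^2g'$ is of class $C^{2,1/2}$ on $\Xbar$ and agrees with $\xi^2g$ on $M$.

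Finally, the operators $P$ of $g'$ and of $g$ differ by at most $C_n\varepsilon$ in the operator norm from $\|\cdot\|_{2;w}$ to $\|\cdot\|_{0;w}$. For small $\varepsilon$, the former is injective on $C^{2,1/2}_1$ by Lemma \ref{lem:linear}. So $g'$ is nondegenerate by Proposition \ref{prop:lee}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

Fix $\varepsilon=\varepsilon(n)$ as in Proposition \ref{prop:einstein}, and let $Y_*=Y_*(n,\varepsilon)$.

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Let $Y_n=\frac12\min(Y_*,Y(\bS^n))$. Give each $0$-handle the hyperbolic pair of Lemma \ref{lem:seeds}. The Yamabe constant of a disjoint union of positive classes is the least of their Yamabe constants. Attach the remaining handles one at a time by Proposition \ref{prop:handle}, keeping the Yamabe constant greater than $Y_n$ at each step. Then apply Proposition \ref{prop:einstein}.
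\end{proof}

We need a theorem of Wall \cite{Wall}. Let $W$ be a compact manifold of dimension $n+1\ge6$, let $M$ be a union of boundary components, and suppose $(W,M)$ is $2$-connected. Then $W$ is obtained from a collar of $M$ by attaching handles of index at least $3$. Dually, it is obtained from a collar of $\partial W\smallsetminus M$ by attaching handles of index at most $n-2$.

A spin manifold can be an oriented boundary without being a spin boundary. The next lemma deals with this case. We give $S^1$ its nonbounding spin structure.

\begin{lemma}\label{lem:spin}
Let $M$ be a closed spin manifold of dimension $n\ge5$ that is an oriented boundary and has $\alpha(M)=0$. Then $M$ is spin bordant to $F\times S^1$, where $F$ is empty or is a closed spin manifold admitting positive scalar curvature. Only finitely many $F$ are needed for each $n$.
\end{lemma}

\begin{proof}
The groups $\Omega_n^{\mathrm{Spin}}$ are finitely generated and have no odd torsion. By \cite{ABP}, $M\mathrm{Spin}$ splits at the prime $2$ as a wedge of spectra of the forms $\Sigma^{8i}ko$, $\Sigma^{8i}ko\langle2\rangle$, and $\Sigma^dH\bZ/2$, where $ko\langle2\rangle$ is the $1$-connected cover of $ko$.

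The Pontryagin and Stiefel--Whitney numbers of $M$ vanish. So $[M]$ is a torsion class with zero mod $2$ Hurewicz image, and the same is true of its component in each summand. The bottom classes of $ko\langle2\rangle$ and $H\bZ/2$ have nonzero Hurewicz image. Every other torsion class in the homotopy of a summand is a multiple of the Hopf class $[S^1]$ and has degree $1$ or $2$ modulo $8$. Hence either $[M]=0$, or $[M]=[F\times S^1]$ with $\dim F=8i$ or $8i+1$ and $i\ge1$.

If $\dim F=8i+1$, multiplication by $\alpha(S^1)$ is an isomorphism $KO_{8i+1}\to KO_{8i+2}$, so $\alpha(F)=0$. If $\dim F=8i$, then $\alpha(F)=\widehat A(F)$ is even. There is a spin $8i$-manifold with $\widehat A=1$. Subtracting an even multiple of it from $F$, we can arrange that $\alpha(F)=0$, and this does not change $[F\times S^1]$ because $2[S^1]=0$.

In both cases we make $F$ simply connected by spin surgery. It then admits positive scalar curvature by Stolz's theorem \cite{Sto}. The last assertion holds because the torsion subgroup of $\Omega_n^{\mathrm{Spin}}$ is finite.
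\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (c) implies (a). Assume (a). If $M$ is spin, then $\alpha(M)=0$ by \cite{Hit}. If the filling were not orientable, its orientation cover would be a connected Poincar\'e--Einstein manifold bounded by two copies of $M$, both positive. This contradicts the theorem of Witten and Yau \cite{WY}. So (b) holds.

Now assume (b). The surgeries that follow are those of \cite{GrL}. Suppose first that $M$ is not spin, and let $W$ be an oriented null-bordism. By interior surgery we make $W$ connected and simply connected, and then kill the kernel of $w_2\colon\pi_2(W)\to\bZ/2$. Since $w_2$ is nonzero on $\pi_2(M)$, the map $\pi_2(M)\to\pi_2(W)$ is now onto, so $(W,M)$ is $2$-connected. Wall's theorem and Theorem \ref{thm:uniform} give (c).

If $M$ is spin, let $W$ be a spin bordism from $F\times S^1$ to $M$, as in Lemma \ref{lem:spin}. Interior surgery makes $W$ $2$-connected, and then $(W,M)$ is $2$-connected. By Wall's theorem,
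\[
\Xbar=(F\times D^2)\cup_{F\times S^1}W
\]
is obtained from $F\times D^2$ by adding handles of index at most $n-2$. Its boundary is $M$. (The spin structure of $W$ need not extend over $\Xbar$.)

For each of the finitely many nonempty $F$, fix an $\varepsilon$-admissible pair on $F\times D^2$ by Lemma \ref{lem:seeds}. Decrease $Y_n$ so that it is less than all their Yamabe constants. Propositions \ref{prop:handle} and \ref{prop:einstein} then give (c), as in the proof of Theorem \ref{thm:uniform}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:concordance}]
Say that a metric on $M$ \emph{extends} if it is induced by a metric of positive scalar curvature on $\Xbar$ that is a product near $M$.

We first recall why a representative $\gamma'$ of the conformal infinity of a Poincar\'e--Einstein metric $g$ extends when $S_{\gamma'}>0$; compare \cite{GH,GHS}. By \cite{CDLS}, in suitable collar coordinates $t^2g$ is of class $C^{3,1/2}$ and equals $dt^2+\gamma'+O(t^2)$. By \cite{Lee95,Qing}, the solution of $\Delta u=(n+1)u$ with $tu=1+O(t^2)$ gives a $C^2$ compactification $\overline g=u^{-2}g$ with positive scalar curvature on $\Xbar$. It has the same $1$-jet along $M$ as $g_0=dt^2+\gamma'$.

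Following Kobayashi \cite{Kob}, choose a function $\vartheta(t)\in[0,1]$ that is $0$ near $t=0$ and $1$ for $t\ge\delta$, with $|t\vartheta'|+|t^2\vartheta''|\le\delta$. Scalar curvature is affine in the second derivatives of the metric. So the scalar curvature of $g_0+\vartheta(\overline g-g_0)$ is $(1-\vartheta)S_{\gamma'}+\vartheta S_{\overline g}+o(1)$ as $\delta\to0$. Thus $\gamma'$ extends, and so does every metric concordant to it.

By Wall's theorem and Theorem \ref{thm:uniform}, $X$ carries a Poincar\'e--Einstein metric with positive conformal infinity, so such a $\gamma'$ exists. It remains to see that any two metrics that extend are concordant, which is a standard surgery argument. Regard $\Xbar\times[0,1]$ as a bordism, relative to the boundary, from $\Xbar\sqcup\Xbar$ to $M\times[0,1]$. It has one handle of index $j+1$ for each handle of index $j\le n-2$ of $\Xbar$. Hence $M\times[0,1]$ is obtained from $\Xbar\sqcup\Xbar$ by interior surgeries of codimension $n+1-j\ge3$. Put the two extensions on the two copies of $\Xbar$. The surgery theorem of Gromov--Lawson and Schoen--Yau \cite{GrL,SY} changes the metric only near the surgery spheres, and so produces a concordance.
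\end{proof}

We close with a counterpart to the examples of \cite{GH}. Let $Z$ be a closed $2$-connected manifold of dimension $4j\ge8$ with $\widehat A(Z)\ne0$, and let $\Xbar_i$ be the connected sum of $i$ copies of $Z$ with a ball removed. Theorem \ref{thm:uniform} gives a positive conformal infinity on $\partial\Xbar_i=S^{4j-1}$ for each $i$. No two of these are concordant, since a concordance would give positive scalar curvature on a closed spin manifold with $\widehat A\ne0$. So infinitely many components of the space of positive conformal classes on $S^{4j-1}$ contain fillable classes, all with Yamabe constant at least $Y_{4j-1}$. By Theorem \ref{thm:concordance}, only one concordance class contains a class that can be filled on the ball.

\end{document}
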